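\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\Cl}{\mathcal C_n}
\newcommand{\N}{\mathcal N}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\op}[1]{\|#1\|_{\mathrm{op}}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{twr}{Theorem}[section]
\newtheorem{lem}[twr]{Lemma}
\newtheorem{prop}[twr]{Proposition}
\newtheorem{cor}[twr]{Corollary}
\newtheorem{ex}[twr]{Example}
\newtheorem{rem}[twr]{Remark}

\begin{document}

\title{Tail and moment estimates for fermionic chaoses\\ of order four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove two-sided bounds for moments and tails of polynomials of degree four in anticommuting signs. The bounds are deterministic, the constants are universal, and the operator norm is included. Consequently the norm of an arbitrary fermionic Hamiltonian with two-body interactions can be computed up to a universal factor in polynomial time. We also find the optimal order of the error of the generalized Hartree--Fock approximation in terms of the Euclidean norm of the interaction.

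\noindent\textbf{\textit{AMS MSC 2020:}} 60E15, 46L53, 81V74
\end{abstract}

\section{Introduction}

A (homogeneous) fermionic chaos of order $d$ is an operator of the form
$$
S=\sum_{i_1<\ldots<i_d}a_{i_1,\ldots,i_d}\gamma_{i_1}\cdots\gamma_{i_d},
$$
where the coefficients are real and $\gamma_1,\ldots,\gamma_n$ are Hermitian matrices satisfying
\begin{equation}\label{car}
\gamma_i\gamma_j+\gamma_j\gamma_i=2\delta_{ij}.
\end{equation}
The normalized trace plays the role of expectation, so the law of a Hermitian chaos is the distribution of its eigenvalues. A chaos of order one is a multiple of a single sign, and one of order two becomes a multiple of a Rademacher sum after a rotation. Order four has no such normal form. It is the order of two-body interactions between fermions, as in molecular Hamiltonians, the Hubbard model and the Sachdev--Ye--Kitaev (SYK) model. It also contains all Rademacher chaoses of order two, since $\eps_j=\ii\gamma_{2j-1}\gamma_{2j}$ are commuting independent signs.

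For commuting symmetric variables, deterministic formulas for moments were obtained by Gluskin and Kwapie\'n \cite{GK} (order one), Lata{\l}a \cite{L99} (order two) and Adamczak and Lata{\l}a \cite{AL} (order three) under log-concavity of tails, and by Lata{\l}a \cite{L06} for all Gaussian chaoses. Meller treated variables with regularly growing moments, first in order two \cite{M19} and recently in every order \cite{M26}. For instance, if $(a_{i,j})$ is symmetric with zero diagonal and $T_p=\{t: \|t\|_2^2\le p,\ \|t\|_\infty\le1\}$, then
\begin{equation}\label{rad}
\Big\|\sum_{i,j}a_{i,j}\eps_i\eps_j\Big\|_p\sim\sup_{t\in T_p}\sum_it_i\Big(\sum_ja_{i,j}^2\Big)^{1/2}+\sup_{s,t\in T_p}\sum_{i,j}a_{i,j}s_it_j .
\end{equation}

To our knowledge no formula of this kind has been found for fermionic chaoses of order four, even for the operator norm. Hypercontractivity \cite{CL} gives $\|S\|_2\le\|S\|_p\le(p-1)^2\|S\|_2$, and Christiansen \cite{Ch} proved bounds of optimal order for two-body operators in terms of the Euclidean norm of the coefficients. Bravyi, Gosset, K\"onig and Temme \cite{BGKT} approximated the largest eigenvalue within a factor $O(n\log n)$ using Gaussian (quasi-free) states. Constant factors were reached for random coefficients by Hastings and O'Donnell \cite{HO} and for sparse coefficients by Herasymenko, Stroeks, Helsen and Terhal \cite{HSHT}. The latter authors also showed that Gaussian states lose a factor of order $\sqrt n$ in the random case.

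In this article we establish an analogue of \eqref{rad} for every fermionic chaos of order four and every $2\le p\le\infty$. One of its two terms comes from Gaussian states. The other is the support function of a simple convex body, and up to a constant it accounts for everything that Gaussian states miss.

The arguments of \cite{AL,L99,M19,M26} condition on some of the variables, which cannot be done under \eqref{car}. For the upper bound we instead add a convex term to the energy and use a fixed point theorem to obtain nearly optimal states in which quadratic forms have bounded variances on average. For such states the anticommutation relations control the fourth cumulant. The passage from susceptibilities and double commutators to variances goes back to Falk and Bruch \cite{FB}, and cubic anticommutators were exploited in \cite{Ch,HO}. For the lower bound we compare $S$ with a Rademacher sum. We borrow from \cite{HO} the idea of rotating auxiliary generators towards the cubic derivatives of $S$. To handle arbitrary coefficients we perform the rotations one at a time, along a suitable flag of subspaces. Our method does not cover orders greater than four.

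\section{Notation and main results}

Let $\Cl$ be the complex Clifford algebra generated by \eqref{car}. Its trace $\tau$ equals $1$ on the identity and $0$ on all other monomials $\gamma_{i_1}\cdots\gamma_{i_k}$, $i_1<\ldots<i_k$. We put $\|X\|_p=(\tau|X|^p)^{1/p}$, so that $\|X\|_\infty$ is the operator norm, and $\Pro(|X|\ge t)=\tau(\mathbf 1_{[t,\infty)}(|X|))$. Commutators and anticommutators are denoted by $[X,Y]$ and $\{X,Y\}$. The letters $C,c$ stand for positive universal constants whose values may change, and $a\sim b$ means $cb\le a\le Cb$.

Let $\Lambda^k$ be the $k$th exterior power of $\R^n$, with the Euclidean norm $|\cdot|$ in which the elements $e_{i_1}\wedge\ldots\wedge e_{i_k}$, $i_1<\ldots<i_k$, are orthonormal. Sending them to $\gamma_{i_1}\cdots\gamma_{i_k}$ defines a linear map $a\mapsto\gamma(a)$. The operator $\gamma(a)$ is Hermitian for $k=1,4$, while
$$B(a):=\ii\gamma(a)$$
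is Hermitian for $k=2,3$. For $v\in\R^n$ the contraction $\iota_v$ is the adjoint of $a\mapsto v\wedge a$, and $\iota_j=\iota_{e_j}$. We identify $\Lambda^2$ with the real antisymmetric matrices. The counterparts of $T_p$ are
$$
K^k_p=\{x\in\Lambda^k:\ |x|^2\le p,\ \ |\iota_vx|\le|v|\textrm{ for all }v\in\R^n\},\qquad k=2,4.
$$
For $k=2$ the second condition reads $\op{x}\le1$. For $A\in\Lambda^4$ we define
$$
\|A\|_{4,p}=\sup_{x\in K^4_p}\ip{A,x},\qquad \|A\|_{2,2,p}=\sup_{y,z\in K^2_p}\ip{A,y\wedge z}.
$$

\begin{twr}\label{main}
For every $n$, every $A\in\Lambda^4$ and every $2\le p\le\infty$,
$$
\|\gamma(A)\|_p\sim\|A\|_{4,p}+\|A\|_{2,2,p}.
$$
\end{twr}

From Theorem \ref{main} we will deduce an additive estimate for the largest eigenvalue. The maximum below is the largest energy of a Gaussian state, that is, the generalized Hartree--Fock value. The error does not depend on the quadratic part.

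\begin{twr}\label{hf}
For every $h\in\Lambda^2$ and $A\in\Lambda^4$,
$$
0\le\lambda_{\max}\big(B(h)+\gamma(A)\big)-\max_{y\in K^2_\infty}\Big(\ip{h,y}-\tfrac12\ip{A,y\wedge y}\Big)\le C\sqrt n\,|A|.
$$
\end{twr}

Both proofs are completed in Section \ref{s6}. We first list some consequences.

\begin{cor}
Let $A\ne0$, $2\le p<\infty$ and $u_p=\|A\|_{4,p}+\|A\|_{2,2,p}$. Then
$$
\Pro(|\gamma(A)|\ge Cu_p)\le e^{-p},\qquad \Pro(|\gamma(A)|\ge cu_p)\ge e^{-Cp}.
$$
\end{cor}

\begin{proof}
Since $K^k_{2p}\subset\sqrt2K^k_p$, we have $u_{2p}\le2u_p$, and so $\|\gamma(A)\|_{2p}\le C\|\gamma(A)\|_p$. Apply the Chebyshev and Paley--Zygmund inequalities to the spectral distribution of $|\gamma(A)|^p$.
\end{proof}

\begin{cor}\label{alg}
There is a deterministic polynomial time algorithm which, given rational $A\in\Lambda^4$ and $p\in\{2,3,\ldots,\infty\}$, computes $\|\gamma(A)\|_p$ up to a universal factor.
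\end{cor}

\begin{proof}
The norm $\|A\|_{4,p}$ is the value of a semidefinite program. By Lemma \ref{groth}, $\|A\|_{2,2,p}$ is comparable to the supremum of $\E\ip{A,Y\wedge Z}$ over random $Y,Z\in\Lambda^2$ with $\E Y^TY,\E Z^TZ\preceq I$ and $\E|Y|^2,\E|Z|^2\le p$. This is a semidefinite program in the matrix of second moments of $(Y,Z)$. Both programs have $O(n^4)$ variables, and their feasible sets have polynomially bounded outer radii and inverse inner radii. The ellipsoid method therefore solves them to the required accuracy.
\end{proof}

The factor cannot be made arbitrarily close to $1$ unless $\mathrm P=\mathrm{NP}$, since the problem contains the computation of $\max_{\eps,\eps'}\sum a_{i,j}\eps_i\eps_j'$ (see \cite{AN}). We stress that Corollary \ref{alg} concerns the norm and not the one-sided quantity $\lambda_{\max}$.

\begin{rem}
Theorem \ref{main} and Corollary \ref{alg} yield estimates for all polynomials of degree at most four. Indeed, for $|t|\le1$ the map $\gamma(a)\mapsto t^k\gamma(a)$, $a\in\Lambda^k$, is an average of sign changes of the generators. Hence the $L_p$-norm of such a polynomial is comparable to the sum of the norms of its homogeneous parts. Real and imaginary coefficients are separated by taking adjoints. Finally, multiplying a part of order $k$ by $4-k$ new generators gives a chaos of order four with the same norms.
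\end{rem}

\begin{ex}
Suppose that $|\iota_vA|\le L|A|/\sqrt n$ for all unit vectors $v$, where $L\geq 1$. Testing with a multiple of $A$ gives
$$\|\gamma(A)\|_p\ge cL^{-1}\sqrt{\min(p,n)}\,|A|.$$
Thus a deterministic condition already forces the norm to exceed the standard deviation by a factor of order $\sqrt n$.

In the SYK model the coefficients are independent standard Gaussian variables. Net arguments show that with high probability $|A|\sim n^2$, $L\le C$ and $|\ip{A,y\wedge z}|\le Cn|y||z|$. Then $\|\gamma(A)\|_p\sim\sqrt{\min(p,n)}\,|A|$ for all $p\ge2$, which for $p=\infty$ agrees with \cite{HO}. Here $\|A\|_{2,2,\infty}\le C|A|$, so the factor $\sqrt n$ in Theorem \ref{hf} is optimal.
\end{ex}

Section \ref{s3} contains the algebraic facts that we need. In Section \ref{s4} we bound $\|A\|_{4,p}$ by the moments of the chaos. Section \ref{s5} deals with the supremum of the energy over states with few particles, and Section \ref{s6} concludes the proofs. Two known tools are stated and proved in the Appendix.

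\section{Preliminary facts}\label{s3}

Orthogonal transformations of $\R^n$ induce trace preserving automorphisms of $\Cl$ and preserve the sets $K^k_p$, so we may work in any orthonormal basis. For $a\in\Lambda^k$ and $v\in\R^n$ we have
\begin{equation}\label{basic}
\gamma(v)\gamma(a)=\gamma(v\wedge a+\iota_va),\quad \gamma(a)\gamma(v)=(-1)^k\gamma(v\wedge a-\iota_va),\quad \sum_j|\iota_ja|^2=k|a|^2.
\end{equation}
In particular $|x|^2\le n/k$ for $x\in K^k_\infty$. For $a\in\Lambda^3$ let $\rho_a=(\ip{\iota_ia,\iota_ja})_{i,j\le n}$. This is a positive semidefinite matrix of trace $3|a|^2$.

\begin{lem}
For $b\in\Lambda^2$ and $a,x\in\Lambda^3$,
\begin{gather}
B(b)^2=|b|^2-\gamma(b\wedge b),\qquad B(a)^2=\sum_jB(\iota_ja)^2-2|a|^2,\label{squares}\\
\|\{B(x),B(a)\}\|_2^2\le4\ip{x,a}^2+24\tr(\rho_x\rho_a).\label{anti}
\end{gather}
\end{lem}

\begin{proof}
Distinct quadratic monomials anticommute unless they are disjoint, which gives the first identity. Distinct cubic monomials anticommute unless they share exactly one index. If that index is $j$, the monomials are $\gamma_jM$ and $\gamma_jM'$, and their product is $MM'$. So the cross terms in the second identity agree, and the diagonal terms agree by \eqref{basic}. Polarization yields
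$$\{B(x),B(a)\}=2\ip{x,a}-2\gamma\Big(\sum_j\iota_jx\wedge\iota_ja\Big).$$
The wedge product $\Lambda^2\otimes\Lambda^2\to\Lambda^4$ has norm at most $\sqrt6$, and $|\sum_j\iota_jx\otimes\iota_ja|^2=\tr(\rho_x\rho_a)$. This proves \eqref{anti}.
\end{proof}

A matrix $R$ acts on $\Lambda^k$ by $\Lambda R(v_1\wedge\ldots\wedge v_k)=Rv_1\wedge\ldots\wedge Rv_k$. For $b\in\Lambda^2$ consider the skew-adjoint operator $\delta_b=\frac{d}{dt}\Lambda(I+tb)|_{t=0}$. On $\Lambda^2$ it is given by $\delta_by=by-yb$. By \eqref{basic}, $[\gamma(b),\gamma(v)]=2\gamma(bv)$, and therefore
\begin{equation}\label{double}
[B(b),[B(b),\gamma(a)]]=-4\gamma(\delta_b^2a).
\end{equation}

\begin{lem}\label{bern}
If $\mathcal E$ is an orthogonally invariant seminorm on $\Lambda^4$, then $\mathcal E(\delta_bA)\le C\op b\,\mathcal E(A)$.
\end{lem}

\begin{proof}
For diagonal $R$, the operator $\Lambda R$ is affine in each diagonal entry. By convexity and the singular value decomposition, $\mathcal E(\Lambda R\,A)\le\op R^4\mathcal E(A)$ for every $R$. If $\op b\le1$, the polynomial $t\mapsto\Lambda(I+tb)A$ has degree at most four and seminorm at most $16\mathcal E(A)$ on $[-1,1]$. Interpolation at five points bounds its coefficients.
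\end{proof}

\begin{lem}\label{riesz}
Let $s_j$ be commuting Hermitian unitaries such that every nonempty product of distinct $s_j$'s has trace zero. Let $t=(t_j)$, $t_j\in[-1,1]$. Then for every $X$ and $p\ge2$,
$$\Big|\tau\Big(\prod_j(1+t_js_j)\,X\Big)\Big|\le e^{|t|^2/p}\|X\|_p.$$
\end{lem}

\begin{proof}
The product is positive, its $L_1$-norm is $1$ and its $L_2$-norm is at most $e^{|t|^2/2}$. So its $L_{p/(p-1)}$-norm is at most $e^{|t|^2/p}$, and H\"older's inequality applies.
\end{proof}

In a suitable basis any $y\in K^2_\infty$ equals $\sum_jt_je_{2j-1}\wedge e_{2j}$ with $|t_j|\le1$. Expanding the density $G_y=\prod_j(1+\ii t_j\gamma_{2j-1}\gamma_{2j})$ we find that for $h\in\Lambda^2$ and $A\in\Lambda^4$,
\begin{equation}\label{gauss}
\tau(G_yB(h))=\ip{h,y},\qquad\tau(G_y\gamma(A))=-\tfrac12\ip{A,y\wedge y}.
\end{equation}

Let $\psi$ be a unit vector in a Hilbert space on which $\Cl$ acts, and write $\ip X_\psi=\ip{\psi,X\psi}$. We define the mean $m_\psi\in\Lambda^2$, the fourth cumulant $\kappa_\psi\in\Lambda^4$ and the symmetric covariance operator $\Sigma_\psi$ on $\Lambda^2$ by
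\begin{gather*}
\ip{m_\psi,b}=\ip{B(b)}_\psi,\qquad \ip{\kappa_\psi,A}=\ip{\gamma(A)}_\psi+\tfrac12\ip{A,m_\psi\wedge m_\psi},\\
\ip{b,\Sigma_\psi b}=\ip{B(b)^2}_\psi-\ip{B(b)}_\psi^2.
\end{gather*}
Since $\|B(v\wedge w)\|_\infty\le|v||w|$, we always have $\op{m_\psi}\le1$.

We mostly use the action by left multiplication on the Fock space $\mathcal F=L_2(\Cl,\tau)$, identified with the complex exterior algebra. Its vacuum $\Omega=1$ satisfies $\ip X_\Omega=\tau(X)$. On $\mathcal F$ we have $\gamma(v)=\iota_v+\iota_v^*$. The number operator $\N=\sum_j\iota_j^*\iota_j$ multiplies a monomial by its degree. The Hermitian operator $\gamma'(v)=\ii(\iota_v^*-\iota_v)$ has norm $|v|$ and anticommutes with all $\gamma(w)$. For any orthonormal basis $(v_j)$,
\begin{equation}\label{number}
\gamma(v)+\ii\gamma'(v)=2\iota_v,\qquad \N=\frac n2+\frac\ii2\sum_j\gamma(v_j)\gamma'(v_j).
\end{equation}

The next lemma is the reason why the set $K^4_p$ appears in Theorem \ref{main}.

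\begin{lem}\label{pauli}
For every unit vector $\psi\in\mathcal F$ we have $|m_\psi|^2\le2\ip\N_\psi$ and
$$
|\ip{\iota_v\kappa_\psi,a}|\le2\|\iota_v\psi\|\Big(\sum_j\ip{\iota_ja,\Sigma_\psi\iota_ja}\Big)^{1/2},\qquad v\in\R^n,\ a\in\Lambda^3.
$$
\end{lem}

\begin{proof}
If $X\in\Cl$ is odd and Hermitian, then $\ii\gamma'(v)X$ is Hermitian. So by \eqref{number},
\begin{equation}\label{odd}
\tfrac12|\ip{[\gamma(v),X]}_\psi|=|\mathrm{Im}\ip{\gamma(v)\psi,X\psi}|=2|\mathrm{Im}\ip{\iota_v\psi,X\psi}|\le2\|\iota_v\psi\|\,\|X\psi\|.
\end{equation}
Write $m=m_\psi$. Taking $X=\gamma(w)$ we get $|\iota_vm|\le2\|\iota_v\psi\|$, and the first claim follows by summing the squares over a basis.

Now let $w_j=\ip{m,\iota_ja}$ and $X=B(a)-\gamma(w)$. We have
$$\tfrac12\ip{m\wedge m,v\wedge a}=\ip{\iota_vm\wedge m,a}=\ip{m,v\wedge w}.$$
Hence, by \eqref{basic},
$$\tfrac12\ip{[\gamma(v),X]}_\psi=\ii\ip{\gamma(v\wedge a)}_\psi+\ii\ip{m,v\wedge w}=\ii\ip{\iota_v\kappa_\psi,a}.$$
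Moreover $\{B(a),\gamma(w)\}=2\sum_jw_jB(\iota_ja)$, so \eqref{squares} gives
$$X^2=\sum_j\big(B(\iota_ja)-w_j\big)^2-2|a|^2.$$
It remains to use \eqref{odd}.
\end{proof}

\section{Comparison with the one dimensional case}\label{s4}

This section is devoted to the following bound.

\begin{prop}\label{lower}
For $2\le p<\infty$ we have $\|A\|_{4,p}\le C\|\gamma(A)\|_p$.
\end{prop}

We first split the coordinates into blocks and choose a family of almost anticommuting cubic forms correlated with the derivatives of $\gamma(A)$. Given subspaces $\{0\}=V_0\subset V_1\subset\ldots$ of $\R^n$, let $A_s$ be the orthogonal projection of $A$ onto $\Lambda^4(V_s^\perp)$ and let
$$\sigma_s=\max_{|v|=1}|\iota_vA_s|.$$
This sequence is nonincreasing.

\begin{lem}\label{flag}
There are subspaces $V_s$ as above, equal to $\R^n$ for large $s$, a partition of $\{1,\ldots,n\}$ into consecutive intervals $I_s$ with $|I_s|\le2^{s+1}$, orthonormal bases $(e_r)_{r\in I_s}$ of $V_{s+1}\ominus V_s$, and elements $x_r\in\Lambda^3(V_s^\perp)$, $r\in I_s$, with $|x_r|\le1$, such that
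\begin{gather}
\sum_{r\in I_s}\ip{x_r,\iota_rA_s}\ge2^s\big(\sigma_{s+1}-\tfrac38\sigma_s\big)\quad\textrm{for all }s\geq 0,\label{mass}\\
\sum_{r=1}^n\|\{B(x_r),B(a)\}\|_2^2\le C|a|^2\quad\textrm{for all }a\in\Lambda^3.\label{bessel}
\end{gather}
\end{lem}

\begin{proof}
Suppose that $V_s$ and all $x_r$ with $r\in I_t$, $t<s$, have been chosen. Put $R_t=\sum_{r\in I_t}\rho_{x_r}$, so that $\tr R_t\le3\cdot2^{t+1}$. Let $V_{s+1}$ be spanned by $V_s$ and
\begin{enumerate}
\item the $2^s$ leading eigenvectors of the quadratic form $|\iota_vA_s|^2$ on $V_s^\perp$ (all of $V_s^\perp$ if its dimension is smaller),
\item for each $t<s$, the eigenvectors of $R_t$ with eigenvalues greater than $16\cdot2^{-(s-t)/2}$.
\end{enumerate}
The space $W=V_{s+1}\ominus V_s$ has dimension at most $2^s(1+\frac38\sum_{j\ge1}2^{-j/2})<2^{s+1}$. By the first item, the form $|\iota_vA_s|^2$ has trace at least $2^s\sigma_{s+1}^2$ on $W$.

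Let $W'$ consist of those $v\in W$ for which $\iota_vA_s$ is orthogonal to all $x_r$ with $r\in I_t$, $t\le s-5$. Its codimension in $W$ is at most $2^{s-3}$. Extend an orthonormal basis of $W'$ to one of $W$. Set $x_r=\iota_rA_s/\sigma_s$ if $e_r\in W'$ and $\sigma_s>0$, and $x_r=0$ otherwise. If $\sigma_s=0$, then \eqref{mass} is trivial. Otherwise its left-hand side is at least $2^s\sigma_{s+1}^2/\sigma_s-2^{s-3}\sigma_s$, and we use $\sigma_{s+1}^2/\sigma_s\ge\sigma_{s+1}-\sigma_s/4$.

We turn to \eqref{bessel}. The maps $v\mapsto\iota_vA_s/\sigma_s$ are contractions, and the $x_r$'s from blocks $I_s,I_t$ with $|s-t|\ge5$ are orthogonal. Thus $\sum_r\ip{x_r,a}^2\le5|a|^2$.

Next, $\sum_r|\iota_v\iota_rA_t|^2=3|\iota_vA_t|^2$ shows that $R_t\preceq3I$. For $j\geq 1$, an eigenvector of $R_t$ with eigenvalue greater than $16\cdot2^{-j/2}$ lies in $V_{t+j+1}\ominus V_t$. Denoting by $P_t$ the projection onto $V_t$, we obtain
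$$
\sum_tR_t\preceq16\sum_{j\ge1}2^{-(j-1)/2}\sum_t(P_{t+j+1}-P_t)\preceq16\sum_{j\ge1}2^{-(j-1)/2}(j+1)I\preceq CI.
$$
Now \eqref{bessel} follows from \eqref{anti}.
\end{proof}

In the rest of this section we work in the basis given by Lemma \ref{flag}. We adjoin to $\Cl$ new generators $\eta_1,\ldots,\eta_n,\xi_1,\ldots,\xi_n$, so that all $3n$ generators satisfy \eqref{car}.

\begin{lem}\label{rot}
For every $\theta\in(0,1]$ there is a random even unitary $U$ in the algebra generated by the $\gamma_j$'s and $\eta_j$'s such that for all $s$ and $r\in I_s$,
$$
\E\,\tau\big(U^*\eta_rU\,B(\iota_rA)\big)\ge\frac\theta2\ip{x_r,\iota_rA_s}-C\theta^2\sigma_s.
$$
\end{lem}

\begin{proof}
Let $\beta_1,\ldots,\beta_n$ be independent and uniform on $\{0,1\}$. Put
$$X_j=B(x_j),\qquad U_j=\exp(\theta\beta_j\eta_jX_j/2),\qquad U=U_1\cdots U_n.$$
The $U_j$'s are unitary, because $\eta_jX_j$ is skew-Hermitian. For $j\ne r$ the operator $U_j$ commutes with $\eta_r$, while
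$$U_r^*\eta_rU_r=\eta_rU_r^2=\eta_r\cos(\theta\beta_rX_r)+\beta_r\sin(\theta X_r).$$
The first summand does not contribute to the trace in question, as no other factor involves $\eta_r$. Let $U'=U_{r+1}\cdots U_n$. Neither $X_r$ nor $U'$ involves the generators $\gamma_j$ with $e_j\in V_s$. So we may replace $B(\iota_rA)$ by $Y=B(\iota_rA_s)$, which satisfies $\|Y\|_2\le\sigma_s$. The trace becomes $\beta_r\tau(\sin(\theta X_r)U'YU'^*)$.

For $Z\in\Cl$ let $\Phi_jZ$ be the trace preserving conditional expectation of $\E U_jZU_j^*$ onto $\Cl$. Integrating out $(\beta_j,\eta_j)$ for $j=n,n-1,\ldots,r+1$, we get
\begin{equation}\label{chan}
\E\,\tau\big(U^*\eta_rU\,B(\iota_rA)\big)=\tfrac12\tau\big(\sin(\theta X_r)\,\Phi_{r+1}\cdots\Phi_nY\big).
\end{equation}
The substitution $\eta_j\mapsto-\eta_j$ exchanges $U_j$ and $U_j^*$, so $\Phi_j$ is self-adjoint on $L_2(\Cl)$. It is the average of the identity and a contraction, hence $0\preceq\Phi_j\preceq I$. Since $Y$ is odd, $[\eta_jX_j,Y]=\eta_j\{X_j,Y\}$, and
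$$\ip{Y,(I-\Phi_j)Y}=\tfrac12\E\|U_jYU_j^*-Y\|_2^2\le\theta^2\|\{X_j,Y\}\|_2^2.$$
Lemma \ref{union} and \eqref{bessel} give $\|\Phi_{r+1}\cdots\Phi_nY-Y\|_2\le C\theta\sigma_s$. Finally $\|\sin(\theta X_r)\|_2\le\theta$ and, by \eqref{anti},
$$\|\sin(\theta X_r)-\theta X_r\|_2\le\theta^2\|X_r^2\|_2\le C\theta^2.$$
Thus \eqref{chan} differs from $\frac\theta2\tau(X_rY)=\frac\theta2\ip{x_r,\iota_rA_s}$ by at most $C\theta^2\sigma_s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Define
$$M=\max\Big\{\sum_s2^su_s\sigma_s:\ 0\le u_s\le1,\ \sum_s2^su_s^2\le p\Big\}.$$
Every monomial of $A_s-A_{s+1}$ contains an index from $I_s$. Hence for $x\in K^4_p$,
$$\ip{A,x}\le\sum_s\sum_{r\in I_s}|\iota_rA_s||\iota_rx|\le\sum_s\sigma_s\sum_{r\in I_s}|\iota_rx|.$$
The numbers $u_s=2^{-s-1}\sum_{r\in I_s}|\iota_rx|$ lie in $[0,1]$ and satisfy $\sum_s2^su_s^2\le2p$. Therefore $\|A\|_{4,p}\le3M$, and it suffices to bound $M$.

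Replacing each $\gamma_j$ by $\gamma_j\cos\varphi+\xi_j\sin\varphi$ turns $\gamma(A)$ into a trigonometric polynomial in $\varphi$ of degree at most four and of constant $L_p$-norm. Its derivative at $0$ is $S'=\sum_r\xi_r\gamma(\iota_rA)$. By Bernstein's inequality, $\|S'\|_p\le4\|\gamma(A)\|_p$.

The maximum defining $M$ is attained at a sequence $u_s=\min(1,\lambda\sigma_s)$ with $\lambda>0$, which is nonincreasing. Put $t_r=u_s$ for $r\in I_s$, so that $|t|^2\le2p$. For each value of $U$ from Lemma \ref{rot}, the operators $s_r=\ii U^*\eta_rU\xi_r=U^*(\ii\eta_r\xi_r)U$ satisfy the assumptions of Lemma \ref{riesz}. As $S'$ is linear in the $\xi_r$'s,
$$
\sum_rt_r\tau\big(U^*\eta_rU\,B(\iota_rA)\big)=\tau\Big(\prod_r(1+t_rs_r)S'\Big)\le4e^2\|\gamma(A)\|_p.
$$
Monotonicity of $(u_s)$ gives $\sum_s2^su_s\sigma_{s+1}\ge(M-\sigma_0)/2$. Taking expectations and using Lemma \ref{rot} and \eqref{mass}, we arrive at
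$$4e^2\|\gamma(A)\|_p\ge\frac\theta2\Big(\frac M8-\frac{\sigma_0}2\Big)-C\theta^2M.$$
Since $\sigma_0\le|A|=\|\gamma(A)\|_2$, a small universal $\theta$ yields $M\le C\|\gamma(A)\|_p$.
\end{proof}

\section{Estimates for suprema over states}\label{s5}

Fix $2\le p<\infty$. Let $\mathcal P$ be the compact convex set of probability measures $\nu$ on the unit sphere of $\mathcal F$ such that $\int\ip\N_\psi\,d\nu\le p$. The formula
$$\mathcal E(A)=\max_{\nu\in\mathcal P}\Big|\int\ip{\gamma(A)}_\psi\,d\nu\Big|$$
defines an orthogonally invariant seminorm on $\Lambda^4$.

\begin{prop}\label{upper}
We have $\mathcal E(A)\le C(\|A\|_{4,p}+\|A\|_{2,2,p})$.
\end{prop}

After rescaling $A$ and possibly changing its sign, we may assume throughout this section that
$$\mathcal E(A)=\max_{\nu\in\mathcal P}\int\ip{\gamma(A)}_\psi\,d\nu=1.$$
In view of Lemma \ref{pauli}, we look for a nearly optimal $\nu$ for which $\Sigma_\nu:=\int\Sigma_\psi\,d\nu$ is bounded.

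Let $\mathcal D$ be the set of real positive semidefinite $n\times n$ matrices of trace one. For $D\in\mathcal D$ define an inner product on $\Lambda^2$ by
$$Q_D(y,z)=\tr(Dy^Tz)+\frac1p\ip{y,z}.$$
We write $Q_D(y)=Q_D(y,y)$ and
\begin{equation}\label{q}
q(y)^2=\max_{D\in\mathcal D}Q_D(y)=\op y^2+\frac{|y|^2}p.
\end{equation}
By Lemma \ref{pauli},
\begin{equation}\label{three}
\int q(m_\psi)^2\,d\nu\le3\quad\textrm{for all }\nu\in\mathcal P.
\end{equation}
Let $\mathcal P_D$ be the set of those $\nu\in\mathcal P$ which maximize $\int J_D\,d\nu$, where
$$J_D(\psi)=\ip{\gamma(A)}_\psi+\tfrac16Q_D(m_\psi).$$

\begin{lem}\label{second}
If $D\in\mathcal D$ and $\nu\in\mathcal P_D$, then $Q_D(\Sigma_\nu b)\le Cq(b)^2$ for all $b\in\Lambda^2$.
\end{lem}

\begin{proof}
For $t\ge0$ let $g(t)$ be the maximum of $\int J_D\,d\nu'$ over probability measures with $\int\ip\N_\psi\,d\nu'\le t$. The function $g$ is concave and nondecreasing, $g(0)=0$, and $g(p)\le3/2$ by \eqref{three}. So it has a supergradient $\mu\in[0,\frac3{2p}]$ at $p$. Every unit vector $\phi$ satisfies
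$$J_D(\phi)-\mu\ip\N_\phi\le g(p)-\mu p.$$
Integrating against $\nu$, we see that equality holds $\nu$-almost surely.

Fix a vector $\psi$ for which equality holds. Let $m=m_\psi$, define $h\in\Lambda^2$ by $\ip{h,z}=\frac13Q_D(m,z)$, and set
$$H=\gamma(A)-\mu\N+B(h),\qquad \lambda=\ip H_\psi.$$
Since $J_D(\phi)-\mu\ip\N_\phi=\ip H_\phi+\frac16Q_D(m_\phi-m)-\frac16Q_D(m)$, maximality of $\psi$ means that
\begin{equation}\label{opt}
\tfrac16Q_D(m_\phi-m)\le\ip{\lambda-H}_\phi\quad\textrm{for all unit vectors }\phi.
\end{equation}
In particular $\lambda-H\succeq0$ and $H\psi=\lambda\psi$. Write $B=B(b)$ and let $\phi$ be the normalization of $\psi+t(B-\ip B_\psi)\psi$, $t\in\R$. Then $m_\phi-m=2t\Sigma_\psi b+O(t^2)$. Letting $t\to0$ in \eqref{opt} gives
\begin{equation}\label{fb}
\tfrac23Q_D(\Sigma_\psi b)\le\ip{B\psi,(\lambda-H)B\psi}=\tfrac12\ip{[B,[B,H]]}_\psi.
\end{equation}

We estimate the contributions of the three summands of $H$. By \eqref{double} and Lemma \ref{bern},
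$$\Big|\int\ip{[B,[B,\gamma(A)]]}_\psi\,d\nu\Big|\le4\mathcal E(\delta_b^2A)\le C\op b^2.$$
The operator $B$ commutes with all $\gamma'(v)$. Using \eqref{number} in an eigenbasis of $b^2$, and then \eqref{double}, we get
$$\mu\,|\ip{[B,[B,\N]]}_\psi|\le2\mu\tr(b^Tb)\le6|b|^2/p.$$
Finally, $\delta_b^2$ is self-adjoint and $q(\delta_b^2m)\le4\op b^2q(m)$, so
$$|\ip{[B,[B,B(h)]]}_\psi|=4|\ip{h,\delta_b^2m}|=\tfrac43|Q_D(m,\delta_b^2m)|\le C\op b^2q(m)^2.$$
Integrate \eqref{fb} with respect to $\nu$, and use \eqref{three} and the convexity of $Q_D$.
\end{proof}

\begin{lem}\label{fix}
There is $\nu\in\mathcal P$ such that $\int\ip{\gamma(A)}_\psi\,d\nu\ge\frac12$ and $\Sigma_\nu\preceq CI$.
\end{lem}

\begin{proof}
By Lemmas \ref{second} and \ref{groth} there is a universal $C_0$ such that for each $D\in\mathcal D$ the set
$$
F(D)=\big\{D'\in\mathcal D:\ \exists\,\nu\in\mathcal P_D\ \ \forall\,b\in\Lambda^2\quad Q_D(\Sigma_\nu b)\le C_0Q_{D'}(b)\big\}
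$$
is nonempty. It is convex, because $\mathcal P_D$ is convex, $Q_D(\Sigma_\nu b)$ is convex in $\nu$ and $Q_{D'}(b)$ is affine in $D'$. The graph of $F$ is closed, because $\mathcal P$ is weakly compact and $\int J_D\,d\nu$ and $\Sigma_\nu$ are continuous in $(D,\nu)$. Kakutani's theorem gives $D\in F(D)$. For the corresponding $\nu\in\mathcal P_D$ we have $Q_D(\Sigma_\nu b)\le C_0Q_D(b)$ for all $b$. Taking for $b$ the eigenvectors of $\Sigma_\nu$, we conclude that $\Sigma_\nu\preceq\sqrt{C_0}\,I$. The other assertion follows from $\int J_D\,d\nu\ge1$ and \eqref{three}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Take $\nu$ from Lemma \ref{fix} and let $\kappa=\int\kappa_\psi\,d\nu$. For $a\in\Lambda^3$ we have $\sum_j\ip{\iota_ja,\Sigma_\nu\iota_ja}\le C|a|^2$. So Lemma \ref{pauli} and the Cauchy--Schwarz inequality give
$$|\iota_v\kappa|^2\le C\int\|\iota_v\psi\|^2\,d\nu.$$
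The integral is at most $|v|^2$, and its sum over an orthonormal basis is at most $p$. Hence $\kappa\in CK^4_p$. Since $m_\psi\in q(m_\psi)K^2_p$, \eqref{three} yields
\[
\frac12\le\int\ip{\gamma(A)}_\psi\,d\nu=\ip{A,\kappa}-\frac12\int\ip{A,m_\psi\wedge m_\psi}\,d\nu\le C\|A\|_{4,p}+\frac32\|A\|_{2,2,p}.\qedhere
\]
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{hf}}\label{s6}

\begin{proof}[Proof of Theorem \ref{main}]
As $K^k_p=K^k_\infty$ for $p\ge n$, it is enough to consider finite $p$.

By \eqref{gauss} and Lemma \ref{riesz}, $|\ip{A,y\wedge y}|\le2e\|\gamma(A)\|_p$ for $y\in K^2_p$. The form $\ip{A,y\wedge z}$ is symmetric, so polarization gives $\|A\|_{2,2,p}\le4e\|\gamma(A)\|_p$. Together with Proposition \ref{lower} this is the lower bound.

For the upper bound let $k=\lceil p/2\rceil\le p$, and let $P$ be the projection of $\mathcal F$ onto the elements of degree at most $4k$. If $\psi=P\psi$ is a unit vector, the measure with mass $1/4$ at $\psi$ and $3/4$ at $\Omega$ belongs to $\mathcal P$. Hence the Hermitian operator $P\gamma(A)P$ has norm at most $4\mathcal E(A)$. Since $\gamma(A)^k\Omega=(P\gamma(A)P)^k\Omega$,
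$$\|\gamma(A)\|_p\le\|\gamma(A)\|_{2k}=\|\gamma(A)^k\Omega\|^{1/k}\le4\mathcal E(A),$$
and Proposition \ref{upper} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hf}]
The first inequality follows from \eqref{gauss}. For the second we may add a generator and assume that $n$ is even. Let $\Cl$ act on its irreducible module, the Fock space with $n/2$ modes. We recall some standard facts (cf. \cite{BLS}). A nonzero vector is Gaussian if it is annihilated by an $n/2$-dimensional space of complex linear combinations of the generators. Equivalently, it is a multiple of the vacuum for a suitable choice of annihilation operators. Gaussian unit vectors form a compact set which spans the module, and they satisfy Wick's formula $\kappa_\phi=0$. Conjugation by $e^{tB(b)}$, $t\in\mathbb C$, preserves the span of the generators, so $e^{tB(b)}$ maps Gaussian vectors to Gaussian vectors. For a Gaussian unit vector $\phi$, the vector $(B(b)-\ip{m_\phi,b})\phi$ is the image of $\ii b$ under the exterior square of the map $\mathbb C^n\ni v\mapsto\gamma(v)\phi$. This map has norm $\sqrt2$, whence $\Sigma_\phi\preceq4I$.

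We begin with a weaker estimate, in which the error is governed by the compact convex set
$$\mathcal L=\{x\in\Lambda^4:\ |\ip{x,b\wedge b}|\le8|b|^2\textrm{ for all }b\in\Lambda^2\}.$$
Let $\Psi$ be an eigenvector of $H=B(h)+\gamma(A)$ for its largest eigenvalue. As in the construction of Brueckner orbitals in quantum chemistry, choose a Gaussian unit vector $\phi$ maximizing $|\ip{\Psi,\phi}|$. Put
$$\omega(X)=\mathrm{Re}\,\frac{\ip{\Psi,X\phi}}{\ip{\Psi,\phi}},\qquad Z=B(b)-\ip{m_\phi,b}.$$
Maximality gives $\omega(e^{tZ})\le\|e^{tZ}\phi\|$ for all $t\in\mathbb C$. Expanding to second order for real and for imaginary $t$, we get $\omega(Z)=0$ and $0\le\omega(Z^2)\le2\ip{Z^2}_\phi\le8|b|^2$. By \eqref{squares}, the functional $A'\mapsto\omega(\gamma(A'))-\ip{\gamma(A')}_\phi$ on $\Lambda^4$ is therefore represented by some $x\in\mathcal L$, and
$$\lambda_{\max}(H)=\omega(H)=\ip{h,m_\phi}-\tfrac12\ip{A,m_\phi\wedge m_\phi}+\ip{A,x}.$$
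Such a representation exists for every pair $(h,A)$. By the separation theorem, for each unit vector $\psi$ there are a random $y\in K^2_\infty$ and a fixed $x\in\mathcal L$ such that
\begin{equation}\label{dec}
\ip{B(h)+\gamma(A)}_\psi=\E\Big(\ip{h,y}-\tfrac12\ip{A,y\wedge y}\Big)+\ip{A,x}\quad\textrm{for all }h,A.
\end{equation}

It remains to show that $|x|\le C\sqrt n$. Since $x\in\mathcal L$, we have $\|x\|_{2,2,\infty}\le4n$. Also $\|x\|_{4,\infty}\le\sqrt n|x|/2$. Now \eqref{dec} with $h=0$, $A=x$ and Theorem \ref{main} give
$$|x|^2\le\|\gamma(x)\|_\infty+2n\le C(\sqrt n|x|+n),$$
which is the required bound.
\end{proof}

\appendix
\section{Appendix}

The first lemma is a version of the noncommutative Grothendieck inequality of Pisier and Haagerup for the norm \eqref{q}. It is proved by the usual truncation method, see \cite{P}. Algorithmic uses of that inequality were developed in \cite{NRV}. For a square integrable random $Y\in\Lambda^2$ let
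$$\bar q(Y)^2=\max_{D\in\mathcal D}\E Q_D(Y)=\op{\E Y^TY}+\frac1p\E|Y|^2.$$

\begin{lem}\label{groth}
Let $2\le p\le\infty$ and let $\alpha$ be a bilinear form on $\Lambda^2$ with $|\alpha(y,z)|\le q(y)q(z)$. Then $\E\alpha(Y,Z)\le100\,\bar q(Y)\bar q(Z)$ for all $Y,Z$. In particular, every positive semidefinite quadratic form bounded by $q^2$ is bounded by $100Q_D$ for some $D\in\mathcal D$.
\end{lem}

\begin{proof}
Let $\Theta<\infty$ be the best constant and let $\bar q(Y),\bar q(Z)\le1$. Only second moments matter, so we may take $(Y,Z)$ centered Gaussian. Write $\ii Y=\sum_jg_jM_j$ with Hermitian matrices $M_j$ and independent standard Gaussian $g_j$. Then $R=\E Y^TY=\sum_jM_j^2\preceq I$. Wick's formula and the inequality $W^2+W^{*2}\preceq WW^*+W^*W$, applied to $W=M_jM_k$, give
$$\E(Y^TY)^2\preceq R^2+2\sum_jM_jRM_j\preceq3R.$$
Let $Y'=Y\mathbf 1_{[0,49]}(Y^TY)$ and $Y''=Y-Y'$. These matrices are antisymmetric, and
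$$\E q(Y')^2\le50,\qquad\bar q(Y')\le1,\qquad\bar q(Y'')\le\sqrt3/7.$$
Split $Z$ in the same way. From $\alpha(Y,Z)=\alpha(Y',Z')+\alpha(Y'',Z)+\alpha(Y',Z'')$ we get $\Theta\le50+2\sqrt3\,\Theta/7$, so $\Theta\le100$.

The bilinear form of a positive semidefinite quadratic form bounded by $q^2$ satisfies the assumption, by the Cauchy--Schwarz inequality. Thus $\min_D\E(\alpha(Y,Y)-100Q_D(Y))\le0$ for all $Y$. This expression is affine in $D$ and in the matrix of second moments of $Y$. The minimax theorem, on the set where $\E|Y|^2\le1$, gives the last claim.
\end{proof}

The second lemma is a variant, for positive contractions, of the estimate behind Sen's noncommutative union bound \cite{S}.

\begin{lem}\label{union}
If $0\preceq\Phi_j\preceq I$ are operators on a Hilbert space, then for every vector $Y$,
$$\|\Phi_1\cdots\Phi_kY-Y\|^2\le\sum_{j\le k}\ip{Y,(I-\Phi_j)Y}.$$
\end{lem}

\begin{proof}
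For $0\preceq\Phi\preceq I$, the spectral theorem and convexity of the square give $\|\Phi u+(I-\Phi)w\|^2\le\|u\|^2+\ip{w,(I-\Phi)w}$. Take $\Phi=\Phi_1$, $u=\Phi_2\cdots\Phi_kY-Y$, $w=-Y$ and use induction.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AL} R. Adamczak and R. Lata{\l}a, Tail and moment estimates for chaoses generated by symmetric random variables with logarithmically concave tails, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 48 (2012), 1103--1136.

\bibitem{AN} N. Alon and A. Naor, Approximating the cut-norm via Grothendieck's inequality, \emph{SIAM J. Comput.} 35 (2006), 787--803.

\bibitem{BLS} V. Bach, E. H. Lieb and J. P. Solovej, Generalized Hartree--Fock theory and the Hubbard model, \emph{J. Stat. Phys.} 76 (1994), 3--89.

\bibitem{BGKT} S. Bravyi, D. Gosset, R. K\"onig and K. Temme, Approximation algorithms for quantum many-body problems, \emph{J. Math. Phys.} 60 (2019), 032203.

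\bibitem{CL} E. A. Carlen and E. H. Lieb, Optimal hypercontractivity for Fermi fields and related non-commutative integration inequalities, \emph{Comm. Math. Phys.} 155 (1993), 27--46.

\bibitem{Ch} M. R. Christiansen, Hilbert--Schmidt estimates for fermionic 2-body operators, \emph{Comm. Math. Phys.} 405 (2024).

\bibitem{FB} H. Falk and L. W. Bruch, Susceptibility and fluctuation, \emph{Phys. Rev.} 180 (1969), 442--444.

\bibitem{GK} E. D. Gluskin and S. Kwapie\'n, Tail and moment estimates for sums of independent random variables with logarithmically concave tails, \emph{Studia Math.} 114 (1995), 303--309.

\bibitem{HO} M. B. Hastings and R. O'Donnell, Optimizing strongly interacting fermionic Hamiltonians, \emph{Proc. 54th ACM Symposium on Theory of Computing} (2022), 776--789.

\bibitem{HSHT} Y. Herasymenko, M. Stroeks, J. Helsen and B. Terhal, Optimizing sparse fermionic Hamiltonians, \emph{Quantum} 7 (2023), 1081.

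\bibitem{L99} R. Lata{\l}a, Tail and moment estimates for some types of chaos, \emph{Studia Math.} 135 (1999), 39--53.

\bibitem{L06} R. Lata{\l}a, Estimates of moments and tails of Gaussian chaoses, \emph{Ann. Probab.} 34 (2006), 2315--2331.

\bibitem{M19} R. Meller, Tail and moment estimates for a class of random chaoses of order two, \emph{Studia Math.} (2019), arXiv:1708.05856.

\bibitem{M26} R. Meller, Moment estimates for chaoses with regular moment growth, arXiv:2610.05829 (2026).

\bibitem{NRV} A. Naor, O. Regev and T. Vidick, Efficient rounding for the noncommutative Grothendieck inequality, \emph{Theory Comput.} 10 (2014), 257--295.

\bibitem{P} G. Pisier, Grothendieck's theorem, past and present, \emph{Bull. Amer. Math. Soc.} 49 (2012), 237--323.

\bibitem{S} P. Sen, Achieving the Han--Kobayashi inner bound for the quantum interference channel by sequential decoding, arXiv:1109.0802 (2011).

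\end{thebibliography}

\end{document}
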